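\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\T}{\mathbf T}
\newcommand{\OO}{\mathcal O}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\eps}{\varepsilon}

\title[A uniform form of Boston's conjecture]{A Uniform Form of Boston's Unramified Conjecture for Odd Representations into $\operatorname{GL}_2$}
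\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F80; Secondary 11F33, 11S15}
\keywords{Fontaine--Mazur conjecture, Galois representations, ramification of bounded depth, root discriminants}

\begin{document}
\begin{abstract}
For each $N\ge1$ we prove that there is a number field $L_N$ such that every continuous odd representation $\rho:G_\Q\to\GL_2(A)$ of level $N$ factors through $\Gal(L_N/\Q)$. Here $A$ is any profinite commutative ring in which $2$ is invertible. The level bounds only the upper ramification breaks, and no inertia group is assumed to have finite image. Consequently, only finitely many odd $\GL_2$-extensions of $\Q$ have root discriminant below a given bound. When $N$ is also invertible in $A$, we prove the effective estimate $\log\#\rho(G_\Q)\ll N^5(\log 2N)^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Odd representations of bounded depth}
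All coefficient rings are commutative and all representations are continuous. A \emph{pro-$p$ ring} is a complete Noetherian local ring whose residue field is finite of characteristic $p$. For a prime $\ell$, let $I_\ell\subset G_\ell\subset G_\Q$ be an inertia group and a decomposition group, and let $G_\ell^u$ be the ramification groups in the upper numbering. Boston \cite{Boston} proposed the following extension of the unramified Fontaine--Mazur conjecture.

\begin{conjecture}\label{conj}
Let $K$ be a number field and $A$ a pro-$p$ ring. If a representation $G_K\to\GL_n(A)$ ramifies at only finitely many places, none of them above $p$, then its image is finite.
\end{conjecture}

A representation $\rho:G_\Q\to\GL_2(A)$ is \emph{odd} if complex conjugation $c$ has determinant $-1$. Under residual hypotheses, odd cases of the conjecture were proved by Allen--Calegari \cite{AC}, Calegari--Geraghty \cite{CG} and Calegari \cite{Cal}. Building on Zhang \cite{Z26}, Luo \cite[Theorem~1.2]{Luo} proved that an odd, finitely ramified $\rho$ over a pro-$p$ ring has finite image whenever $\rho(I_p)$ is finite. In that theorem $p$ is odd, and there is a further local hypothesis when $p=3$ and $A$ has characteristic zero.

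We say that $\rho$ has \emph{level $N$} if it is unramified at the primes not dividing $N$ and
\begin{equation}\label{eq:level}
\rho(G_\ell^u)=1\qquad\text{for all }\ell\mid N\text{ and all }u>v_\ell(N)-1.
\end{equation}
This is ramification of bounded depth in the sense of Hajir and Maire \cite{HM}. Every character of level $N$, with any coefficients, factors through $\Gal(\Q(\zeta_N)/\Q)$. Our main result is an analogue in dimension two.

\begin{theorem}\label{thm:main}
For every $N\ge1$ there is a finite Galois extension $L_N/\Q$ with the following property. If $A$ is a profinite ring with $2\in A^\times$ and $\rho:G_\Q\to\GL_2(A)$ is odd of level $N$, then $\rho$ factors through $\Gal(L_N/\Q)$.
\end{theorem}

A representation as in Luo's theorem has finite image on every wild inertia group, so it has a level. Theorem~\ref{thm:main} therefore contains that theorem, with no condition at $p=3$. It goes further in two ways.

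First, the hypothesis at $p$ is weaker: it suffices that $\rho(G_p^u)$ be finite for one $u$. Over a $p$-adic field this is equivalent to the finiteness of $\rho(I_p)$, by Sen's theorem \cite{Sen}. Over $\F_p[[t]]$ it is not. For example, take the universal flat deformation, with fixed determinant, of the $p$-torsion of a supersingular elliptic curve over $\Q_p$. Its reduction modulo $p$ has bounded depth and infinite inertia image.

Second, the conclusion is uniform. One field serves for all odd primes, all residual representations and all coefficient rings, Noetherian or not. For $A=\overline\F_p$ with $p$ fixed, this is a known consequence of Serre's conjecture \cite{KW}.

Call a finite Galois extension $L/\Q$ an \emph{odd $\GL_2$-extension} if $\Gal(L/\Q)$ has a faithful odd representation over some $\Z[1/2]$-algebra.

\begin{corollary}\label{cor:rd}
For every real number $B$, only finitely many odd $\GL_2$-extensions of $\Q$ have root discriminant at most $B$.
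\end{corollary}

The proof studies the universal representations of level $N$. We show that a local representation of bounded depth over $k[[t]]$ is an algebraic, and not merely formal, family on the Emerton--Gee stack. This places it on a crystalline locus of small weight, where finiteness theorems of Pan and Zhang apply. In characteristic zero we use Pan's classicality theorem. For large $p$ we use the weight-one case of Serre's conjecture.

\subsection{An effective bound}
In the setting of Conjecture~\ref{conj}, where the residue characteristics do not divide the level, we can bound the image.

\begin{theorem}\label{thm:eff}
There is an absolute, effectively computable constant $C_0$ such that
\[
\log\#\rho(G_\Q)\le C_0N^5(\log 2N)^2
\]
for every profinite ring $A$ with $2N\in A^\times$ and every odd $\rho:G_\Q\to\GL_2(A)$ of level $N$. If $N$ is a large power of $2$, some such $\rho$ has $\log\#\rho(G_\Q)\ge\frac1{10}N\log N$.
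\end{theorem}

Thus a power of $N$ is the correct shape for the bound, although we do not determine the best exponent. The proof attaches a Katz modular form of weight one to $\rho$ by the doubling method of \cite{CG,Cal}; see \cite{BK} for earlier work on residually reducible weight-one forms. In place of patching we use the depth of modules of covariants of a torus, an idea that goes back to Stanley \cite{Stanley}.

We do not treat even representations or residue characteristic $2$. We also obtain no explicit bound when a residue characteristic divides $N$.

\subsection{Organization and notation}
Section~\ref{sec:inputs} states the results that we quote. Section~\ref{sec:main} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:rd}. Section~\ref{sec:eff} proves Theorem~\ref{thm:eff}.

The prime $p$ is always odd. The $p$-adic cyclotomic character $\eps$ has Hodge--Tate weight $1$, and Frobenius elements are arithmetic. We write $\OO$ for the integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. Replacing $N$ by $8N$, we assume that $8\mid N$. Let $L_0$ be the compositum of $\Q(\zeta_N)$ and the fields cut out by the weight-one eigenforms on $\Gamma_1(N^2)$. It is a number field by the Deligne--Serre theorem.

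\section{Arithmetic inputs}\label{sec:inputs}

Let $S$ be a finite set of primes containing $p$ and $\infty$, and put $G=G_{\Q,S}$. Let $\bar\rho:G\to\GL_2(k)$ be odd and semisimple, with $\bar\rho(c)=\operatorname{diag}(1,-1)$. Let $R$ be its universal pseudodeformation ring over $\OO$, and let $E$ be the universal Cayley--Hamilton quotient of $R[[G]]$. Then $E$ is finite over $R$ \cite[Proposition~3.6]{WE}, and the idempotents $(1\pm c)/2$ make it a generalized matrix algebra \cite[\S\S1.3--1.4]{BC}:
\[
E=\begin{pmatrix}R&B\\ C&R\end{pmatrix}.
\]
If $\bar\rho$ is irreducible, then $E=M_2(R)$. The image of $\ker\bar\rho$ in $E^\times$ is pro-$p$. These constructions commute with enlarging $\OO$.

\begin{theorem}[Pan, Zhang]\label{thm:fin}\leavevmode
\begin{enumerate}
\item[(i)] Fix a determinant of finite order. The ring of ordinary pseudodeformations of $\bar\rho$, with a chosen character $\psi_1$ of $G_p$, is finite over $\OO[[1+p\Z_p]]$ through $\psi_1|_{I_p}$.
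\item[(ii)] Suppose that $\bar\rho|_{G_p}$ is absolutely irreducible. The ring of deformations of $\bar\rho$ with fixed determinant that are crystalline at $p$, with fixed distinct Hodge--Tate weights, is finite over $\OO$.
\item[(iii)] The ring $R$ is equidimensional of dimension $4$, and so is the big $p$-adic Hecke algebra of any tame level.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) is \cite[Theorems~4.1.1, 4.1.2 and~A.3.1]{Z26}, extending \cite{PanFM}. The ordinary rings are defined in \cite[Theorem~2.6]{Luo}, and a representation with a $G_p$-stable line gives a point of one of them \cite[proof of Proposition~3.3]{Luo}. Part (ii) is the fixed-type finiteness theorem of \cite[Appendix~A]{Z26}; under the Taylor--Wiles hypothesis see also \cite[Theorem~4.2.1]{EGPZ}. Part (iii) is \cite[Theorems~1.2.6, 1.2.7 and~1.2.12]{Z26}.
\end{proof}

\begin{theorem}\label{thm:mod}
Let $\rho:G\to\GL_2(\overline\Q_p)$ be odd and irreducible.
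\begin{enumerate}
\item[(i)] If $\rho|_{G_p}$ is de Rham with distinct weights, then $\rho$ is a Tate twist of the representation of a cuspidal newform.
\item[(ii)] In case \textup{(i)}, suppose that the newform does not have complex multiplication by a subfield of $\Q(\zeta_p)$. Then the only class in $H^1(G,\ad\rho)$ whose restriction lies in $H^1_f(G_p,\ad\rho)$ is zero.
\item[(iii)] If $\rho$ is a point of a big Hecke algebra and is Hodge--Tate with weights $\{0,0\}$, then it comes from a classical form of weight one.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) is \cite[Theorem~1.0.2]{Z24}, which completes work of Skinner--Wiles, Kisin, Emerton, Pan and others. Part (ii) is \cite[Theorem~5.4]{NT}. No condition is needed at $\ell\ne p$, since local--global compatibility and genericity give $H^1(G_\ell,\ad\rho)=H^1_f(G_\ell,\ad\rho)$. Part (iii) is \cite[Theorem~1.0.4]{PanLA}; see also \cite{PT}.
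\end{proof}

We next recall the $p$-adic Langlands correspondence, with $\OO$ large enough. Fix a lift $\chi$ of $\det\bar\rho$, and let $R_p^\chi$ be the pseudodeformation ring of $\bar\rho|_{G_p}$ with determinant $\chi$. Consider the corresponding block of locally finite representations of $\GL_2(\Q_p)$ with central character $\zeta=\chi\eps^{-1}$. Let $P$ be the projective generator of the dual category, and put $E_P=\operatorname{End}(P)$. The functor $\mathrm m\mapsto\mathrm m\,\widehat\otimes_{E_P}P$ identifies compact $E_P$-modules with this dual category. For $\mathbf K=\GL_2(\Z_p)$ put $P(\sigma)=\operatorname{Hom}^{\mathrm{cont}}_{\mathbf K}(P,\sigma^\vee)^\vee$.

\begin{theorem}\label{thm:llc}\leavevmode
\begin{enumerate}
\item[(i)] $E_P$ is a finite $R_p^\chi$-algebra.
\item[(ii)] The fibre of $P$ at a closed point $y$ of $\Spec R_p^\chi[1/p]$ is dual to a nonzero admissible Banach representation of finite length. Its constituents are infinite-dimensional unless $y$ is a twist of $1+\eps$.
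\item[(iii)] Let $\tau$ be a trivial or cuspidal inertial type and $\theta$ a continuous character of $\Z_p^\times$. Let $\sigma$ be a $\mathbf K$-stable lattice in $\sigma(\tau)\otimes\Sym^{b-1}\otimes\det^a\otimes(\theta\circ\det)$, with central character $\zeta$. Then $P(\sigma)$ is $\OO$-flat and finite over $R_p^\chi$. Each closed point of the support of $P(\sigma)[1/p]$ is the twist by $\theta\circ\eps$ of the trace of a potentially crystalline representation of type $\tau$ and weights $\{a,a+b\}$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (i) and (ii) see \cite[Theorems~1.3, 1.4 and \S6]{PT}; the constituents in (ii) are those attached to $y$ by the correspondence. By (i), the closed fibre of $P$ is dual to an admissible representation, so $P(\sigma)$ is finite. It is flat because $P$ is projective among compact $\mathbf K$-modules with its central character \cite[Corollary~3.10]{EP10}. The last assertion is the description of locally algebraic vectors in \cite[Theorem~1.3]{CDP} when $y$ is irreducible, and that of the unitary principal series otherwise.
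\end{proof}

Finally we define the universal representations of level $N$. Take $S$ to consist of $\infty$ and the primes dividing $Np$. Let $\bar\rho$ have level $N$, let $k$ be generated by its traces, and let $\OO=W(k)$. Let $\mathfrak I\subset E$ be the two-sided ideal generated by the elements $g-1$, where $g\in I_p$ if $p\nmid N$, and $g\in G_p^u$ with $u>v_p(N)-1$ if $p\mid N$. Put
\[
\bar R=R/\tr(\mathfrak I),\qquad
\bar E=E/(\mathfrak I+\tr(\mathfrak I)E)=\begin{pmatrix}\bar R&\bar B\\ \bar C&\bar R\end{pmatrix}.
\]

\begin{lemma}\label{lem:univ}
For each $p$ there are finitely many such $\bar\rho$. The map $G_\Q\to\bar E^\times$ has level $N$, as does the semisimple representation attached to any point of $\bar R$. An element of $G_\Q$ that is trivial in $\bar E$ for all $p$ and $\bar\rho$ is trivial under every $\rho$ as in Theorem~\ref{thm:main}.
\end{lemma}
\begin{proof}
The conductor of $\bar\rho$ divides $N^2$, so the first claim follows from \cite{KW} and class field theory. For $\ell\ne p$, the groups in \eqref{eq:level} are pro-$\ell$ and lie in $\ker\bar\rho$, so they are trivial in $E$. This gives the claim for $\bar E$. The claim for points follows because the trace form is nondegenerate on the algebra spanned by an odd semisimple representation. For the last claim we may take $A$ finite and local. Then $\rho$ induces a trace-preserving map $E\to M_2(A)$ for some $\bar\rho$, and this map factors through $\bar E$.
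\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:rd}}\label{sec:main}

A two-dimensional pseudocharacter $G_p\to k[[t]]$ gives a point of a local pseudodeformation space. Call it \emph{small} if, for some $a\in\Z$ and $1\le b\le p$, this point lies in the Zariski closure of the traces of crystalline representations with weights $\{a,a+b\}$.

\begin{lemma}\label{lem:small}
Let $V$ be a representation of $G_p$ on $k[[t]]^2$. Suppose that there is $u\ge0$ such that $G_p^s$ acts trivially for all $s>u$. Then the trace of $V$ is small.
\end{lemma}
\begin{proof}
Let $K_\infty/\Q_p$ be the cyclotomic $\Z_p$-extension, $\Gamma$ its Galois group, and $F=\F_p((\pi))$ its field of norms. Let $F_n/F$ be the extension cut out by $V_n=V/t^n$. Write $H_n$ for its Galois group, $e_n$ for its ramification index and $\mathcal A_n$ for its ring of integers. Put
\[
\mathcal D_n=(V_n\otimes_{\F_p}\mathcal A_n)^{H_n},
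\]
so that $\mathcal D_n[1/\pi]$ is the $(\varphi,\Gamma)$-module of $V_n$.

By \cite[\S3.3]{Win}, the upper breaks of $F_n/F$ are at most $\psi_{K_\infty/\Q_p}(u)$. Hence there is an integer $h$, independent of $n$, such that $\pi^h$ lies in the different of $F_n/F$. We claim:
\begin{enumerate}
\item[(a)] $\pi^h$ kills the cokernel of $\mathcal D_{n'}\to\mathcal D_n$ for $n'\ge n$;
\item[(b)] $\pi^hV_n\subset\mathcal A_n\mathcal D_n$;
\item[(c)] $(g-1)\mathcal D_n\subset\pi^j\mathcal D_n$ for $j\ge1$ and $g\in G_p^{u+j}$.
\end{enumerate}
The element $\pi^h$ is a trace from $\mathcal A_{n'}$, so it kills $H^1(H_{n'},-)$ on semilinear $\mathcal A_{n'}$-modules. This gives (a). For (b), take a basis $x_i$ of $\mathcal A_n$ and the dual basis $y_i$ of the inverse different, and write $v=\sum_iy_i\sum_{g\in H_n}g(x_iv)$.

For (c), let $\mathcal G=\Gal(K_\infty(V_n)/\Q_p)$. For $s>u$ the group $\mathcal G^s$ injects into $\Gamma$, so $[\mathcal G^0:\mathcal G^s]\ge e_n$. The lower index corresponding to $u+j$ is therefore at least $e_nj$. By \cite[\S3.3]{Win}, the lower filtration of $\mathcal G$ is the one defined by its action on $F_n$. Thus $(g-1)\mathcal A_n\subset\pi^j\mathcal A_n$, and (c) follows because $g$ is trivial on $V_n$.

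Put $\mathfrak M=\varprojlim\mathcal D_n$. It is $t$-torsion free and $t$-adically complete, and $\mathfrak M/t^n$ embeds in $\mathcal D_n$. By (a) and compactness, the cokernel is killed by $\pi^h$. In particular $\mathfrak M/t$ is free of rank two over $k[[\pi]]$, so $\mathfrak M$ is free of rank two over $k[[t,\pi]]$.

Applying $\varphi$ to (b) and descending from $\mathcal A_n$ gives $\pi^{ph}\mathcal D_n\subset\F_p[[\pi]]\varphi(\mathcal D_n)$. Hence $\pi^{2ph}\mathfrak M$ lies in the span of $\varphi(\mathfrak M)$ modulo every $t^n$, and so it lies in that span. By (c), an open subgroup of $\Gamma$ acts trivially on each $\mathfrak M/\pi^j$. Therefore $\mathfrak M[1/\pi]$ is an \'etale $(\varphi,\Gamma)$-module with coefficients in the \emph{discrete} ring $k[[t]]$. It defines a morphism from $\Spec k[[t]]$ to the Emerton--Gee stack $\mathcal X_2$, whose reduction modulo $t^n$ is $V_n$.

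The reduced substack of $\mathcal X_2$ has finite type over $\F_p$ \cite[Theorem~1.2.1]{EG}. Every representation $G_p\to\GL_2(\overline\F_p)$ has a crystalline lift with weights $\{a,a+b\}$ for some $0\le a\le p-2$ and $1\le b\le p$. So the finitely many corresponding closed crystalline substacks \cite[Theorem~4.8.12]{EG} cover the reduced substack. As $k[[t]]$ is a domain, our morphism factors through one of them. By \cite[Proposition~4.8.10]{EG}, $V$ is a point of the corresponding crystalline lifting ring. Crystalline points are dense in the spectrum of that ring, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:charp}
Let $\rho:G\to\GL_2(k[[t]])$ be odd. Suppose that $\tr\rho|_{G_p}$ is small, or that over a finite extension of $k((t))$ it is a sum of two characters with finite image on $I_p$. Then $\tr\rho$ takes values in $k$.
\end{proposition}
\begin{proof}
In both cases $\det\rho$ is finite on $I_p$. By class field theory it has finite order, so it equals $\det\bar\rho$. It suffices to show that the traces lie in a finite subring of a field of Laurent series over a finite field.

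In the second case $\rho$ gives a point of an ordinary ring. The character $\psi_1$ is trivial on $1+p\Z_p$, because a field of characteristic $p$ has no nontrivial $p$-power roots of unity. So this point kills the maximal ideal of $\OO[[1+p\Z_p]]$, and Theorem~\ref{thm:fin}(i) applies. This is the argument of \cite[Proposition~3.3]{Luo}.

Now let the trace be small. An irreducible crystalline representation with $1\le b\le p$ has irreducible reduction \cite{BLZ}. Suppose that $\bar\rho|_{G_p}$ is reducible over $\bar k$. Then the crystalline representations in question are reducible, with characters $\eps^a$ and $\eps^{a+b}$ on inertia. These are closed conditions on the trace, so we are in the second case.

Otherwise $\rho|_{G_p}$ is a point of a crystalline deformation ring. Unramified twisting splits off the determinant of that ring. Since $\det\rho$ is constant, we may fix the determinant to be $\eps^{2a+b}$ times a Teichm\"uller character. Theorem~\ref{thm:fin}(ii) then applies.
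\end{proof}

For $p\ge5$ the next statement follows from \cite[Theorem~1.2.2]{Z26}. We also need it for $p=3$. As in \cite{Z26}, we look for a smooth modular point on the relevant component. We find one by the density method of Emerton and Pa\v sk\=unas \cite{EP20}.

\begin{proposition}\label{prop:char0}
An odd irreducible $\rho:G\to\GL_2(\overline\Q_p)$ with $\rho(I_p)$ finite has finite image.
\end{proposition}
\begin{proof}
Take $\rho$ to be defined over $\OO$, and let $\chi=\det\rho$, which has finite order. Let $R^\chi$ be the quotient of $R$ with determinant $\chi$. Twisting identifies $R$ with the completed group ring over $R^\chi$ of the maximal abelian pro-$p$ quotient of $G$. By Theorem~\ref{thm:fin}(iii), $\rho$ therefore factors through a three-dimensional domain quotient $D$ of $R^\chi$.

Put $M=D\,\widehat\otimes_{R_p^\chi}P$ and $M(\sigma)=D\otimes_{R_p^\chi}P(\sigma)$. Let $\Lambda$ be the Iwasawa algebra over $\OO$ of the first congruence subgroup of $\SL_2(\Z_p)$.

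\emph{Step 1: $M$ is finitely generated over $\Lambda$.} It suffices to show that $M(\bar\sigma)$ is finite for each irreducible representation $\bar\sigma$ of $\mathbf K$ over $k$ with central character $\bar\zeta$. Such a $\bar\sigma$ is the reduction of a lattice $\sigma$ as in Theorem~\ref{thm:llc}(iii), with $\tau$ trivial, $b\le p$ and $\theta\equiv1\pmod\varpi$. Since $P(\sigma)$ is flat, every $k'[[t]]$-valued point of its support is small, where $k'/k$ is finite. By Proposition~\ref{prop:charp}, the finite $D/\varpi$-module $M(\bar\sigma)$ has no one-dimensional prime in its support. So it is finite.

\emph{Step 2: $M$ has positive rank over $\Lambda$.} Choose primes $0=\mathfrak q_0\subsetneq\mathfrak q_1\subsetneq\mathfrak q_2$ of $D$, with $\mathfrak q_2$ the point $\rho$. The finite $D$-module $\mathrm m_{-1}=D\otimes_{R_p^\chi}E_P$ has full support by Theorem~\ref{thm:llc}(ii). Let $\mathrm m_i$ be the largest quotient of $\mathrm m_{i-1}/\mathfrak q_i\mathrm m_{i-1}$ that is torsion free over $D/\mathfrak q_i$. It is nonzero by Nakayama's lemma. Let $M_i$ be the corresponding quotient of $M$.

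We use the canonical dimension of finitely generated modules over the Auslander regular domain $\Lambda$ \cite{Ven}. It equals $4$ exactly in positive rank, and it drops on passing to the cokernel of an injective endomorphism. An element of $\mathfrak q_{i+1}\setminus\mathfrak q_i$ is injective on $M_i$ and kills $M_{i+1}$, so $\dim M_0\ge\dim M_2+2$. The module $M_2$ is $\OO$-flat. It has infinite rank over $\OO$ by Theorem~\ref{thm:llc}(ii), since the weights of $\rho$ are equal. Hence $\dim M_2\ge2$ and $\dim M_0=4$.

\emph{Step 3: a smooth modular point.} By Step 2 there is a nonzero map $M\to\Lambda$. Duality and Frobenius reciprocity give a nonzero continuous $\mathbf K$-map from the space $\mathcal C_\zeta$ of continuous functions on $\mathbf K$ with central character $\zeta$ to the Banach dual of $M$.

Choose a cuspidal type $\tau$ with determinant $\chi|_{I_p}$ whose two characters have ratio of order greater than $2$. Consider the matrix coefficients of
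\[
\sigma(\tau)\otimes\Sym^{2j-1}\otimes{\det}^{-j},\qquad j\ge1.
\]
They have no common zero, and they span a module over the polynomial functions on $\operatorname{PGL}_2(\Z_p)$. So their span is dense in $\mathcal C_\zeta$. It follows that $M(\sigma)[1/p]\ne0$ for a lattice $\sigma$ in one of these representations.

By Theorem~\ref{thm:llc}(iii), $D$ has a point $\rho'$ that is potentially crystalline of type $\tau$ and weights $\{-j,j\}$. It is irreducible on $G_p$, and the choice of $\tau$ excludes a ramified quadratic self-twist. So Theorem~\ref{thm:mod}(i) and (ii) apply. Local duality and the Euler characteristic formula give $\dim H^1(G_p,\ad\rho')=5$, while $\dim H^1_f(G_p,\ad\rho')=2$. Thus $\dim H^1(G,\ad\rho')\le3$, and $R[1/p]$ is regular at $\rho'$.

The unique component of $\Spec R$ through $\rho'$ contains $\Spec D$. Big Hecke algebras are stable under Tate twists, so $\rho'$ is a point of one whose localization at $\bar\rho$ is a quotient of $R$. By Theorem~\ref{thm:fin}(iii), the whole component lies in its spectrum. Theorem~\ref{thm:mod}(iii) now shows that $\rho$ comes from a form of weight one, so its image is finite.
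\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:univ} it suffices to prove two statements: $G_\Q$ has finite image in each $\bar E^\times$, and $G_{L_0}$ has trivial image when $p$ is large.

Fix $p$ and $\bar\rho$. If $\bar R/p$ were infinite, normalizing a one-dimensional domain quotient would give an odd representation of level $N$ over some $k'[[t]]$ with nonconstant trace. This contradicts Lemma~\ref{lem:small} and Proposition~\ref{prop:charp}. So $\bar R$ and $\bar E$ are finite over $\Z_p$.

By Sen's theorem \cite{Sen}, the ramification groups of a $p$-adic Lie extension are open in the inertia group. Hence $I_p$ has finite image in $\bar E[1/p]^\times$. Each of the finitely many $\overline\Q_p$-points of $\bar R$ then gives a semisimple representation with finite image, by Proposition~\ref{prop:char0} or by class field theory. Some open subgroup $H\subset G_\Q$ therefore acts unipotently on $\bar E[1/p]$.

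If this action were nontrivial, it would give a $\Z_p$-extension of a number field with finite, hence trivial, inertia above $p$. No such extension exists. So $H$ maps into $1+\bar E_\tors$, which is finite. This proves the first statement.

Now suppose that $p\nmid N$ and that $H^1(X_1(N^2)_{\Z[1/N]},\omega)$ has no $p$-torsion. An irreducible $\bar\rho$ of level $N$ comes from a Katz form of weight one on $\Gamma_1(N^2)$ \cite{KW,Edi,CV}. All such forms lift to characteristic zero, so by the Deligne--Serre lemma $\bar\rho$ is trivial on $G_{L_0}$. The same holds for reducible $\bar\rho$.

The image of $G_{L_0}$ in $\bar E^\times$ is thus a pro-$p$ group. Its abelianization is a quotient of the ray class group of $L_0$ modulo $N$. So the image is trivial when $p$ does not divide the order of that group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rd}]
Finitely generated rings are residually finite, so the faithful representation of $\Gal(L/\Q)$ may be taken over a finite $\Z[1/2]$-algebra. Let $\ell$ ramify in $L$, with last upper break $u_\ell\ge0$. The exponent of $\ell$ in the root discriminant is
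\[
\int_{-1}^\infty\Bigl(1-\frac1{\#\rho(G_\ell^u)}\Bigr)du\ge\frac{u_\ell+1}2.
\]
Hence $\rho$ has level $\prod\ell^{\lceil u_\ell\rceil+1}\le B^4$. So $L$ lies in the compositum of the fields $L_N$ with $N\le B^4$.
\end{proof}

\section{Proof of Theorem \ref{thm:eff}}\label{sec:eff}

Throughout this section $p\nmid N$ and $\bar\rho$ has level $N$. In particular $\bar\rho$ is unramified at $p$.

\subsection{Regular sequences on the Cayley--Hamilton algebra}

\begin{lemma}\label{lem:cm}
Any four elements of $R$ that generate an $\mathfrak m_R$-primary ideal form a regular sequence on $R$ and on $E$.
\end{lemma}
\begin{proof}
If $\bar\rho$ is irreducible, then $R$ is a power series ring over $\OO$ modulo three fewer relations than variables, and the claim follows.

Let $\bar\rho=\bar\chi_1\oplus\bar\chi_2$. Consider the graded ring
\[
\mathcal S=\Sym_R(B\oplus C)/(b\otimes b'-bb':b\in B,\ b'\in C).
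\]
By \cite[\S1.3]{BC}, its parts of degree $0,1,-1$ are $R,B,C$. Its completion at the homogeneous maximal ideal represents the lifts of $\bar\rho$ that send $c$ to $\operatorname{diag}(1,-1)$. This functor has tangent space $H^1(G,\ad\bar\rho)$ and obstructions in $H^2(G,\ad\bar\rho)$. Both are compatible with the grading, since matrix entries can be lifted homogeneously.

Put $g=2h^1(G,k)$, $m=h^1(G,\bar\chi_1/\bar\chi_2)$ and $n=h^1(G,\bar\chi_2/\bar\chi_1)$. By the global Euler characteristic formula, the corresponding parts of $H^2$ have dimensions $g-2$, $m-1$ and $n-1$. Grade $\OO[x_1,\dots,x_g,y_1,\dots,y_m,z_1,\dots,z_n]$ by giving $x_i,y_i,z_i$ degrees $0,1,-1$. Let $\mathcal P=\bigoplus\mathcal P_i$ be its base change to the completion $\mathcal P_0$ of its degree-zero part. Then $\mathcal S$ is the quotient of $\mathcal P$ by $g-2$, $m-1$ and $n-1$ elements of degrees $0$, $1$ and $-1$.

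The maximal ideal of $\mathcal P_0$ generates $(\varpi,x,y)\cap(\varpi,x,z)$. The local cohomology of $\mathcal P$ along $(\varpi,x,y)$ lies in cohomological degree $1+g+m$ and in graded degrees $\le-m$. The symmetric statement holds for $(\varpi,x,z)$. Along the sum of the two ideals it lies in cohomological degree $1+g+m+n$. The Mayer--Vietoris sequence gives
\[
\operatorname{depth}_{\mathcal P_0}\mathcal P_i\ge
\begin{cases}g+m+n,&-m<i<n,\\ g+m+1,&i\le-m,\\ g+n+1,&i\ge n.\end{cases}
\]

Fix $j\in\{0,\pm1\}$, and let $\mathcal K$ be the degree-$j$ part of the Koszul complex on the relations. Its homology modules are finite over $R$, and $H_0(\mathcal K)=\mathcal S_j$. The term $\mathcal K_q$ is a sum of modules $\mathcal P_{j-\alpha+\beta}$ with $0\le\alpha<m$, $0\le\beta<n$ and $q\le\alpha+\beta+g-2$. In particular $q+4\le g+m+n$. If $j-\alpha+\beta\le-m$, then $\beta=0$, so $q+4\le g+m+1$. The case $j-\alpha+\beta\ge n$ is symmetric. Thus $\operatorname{depth}\mathcal K_q\ge q+4$ in all cases.

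Tensor $\mathcal K$ with the Koszul complex on lifts of the four given elements. The result has homology of finite length, and its $q$th term has depth at least $q$. By the acyclicity lemma of Peskine and Szpiro, it is exact in positive degrees. Removing the four elements one at a time and using Nakayama's lemma shows that $\mathcal K$ is exact in positive degrees and that the sequence is regular on $\mathcal S_j$.
\end{proof}

Enlarge $k$ so that $\bar\rho|_{G_p}$ has constituents $\mu_1,\mu_2$ over $k$. Fix a Frobenius lift $\phi\in G_p$.

\begin{lemma}\label{lem:gamma}
There is an element $\gamma$ of wild inertia such that $\eps(\gamma)$ generates $1+p\Z_p$, and such that $\phi$ and $\gamma$ generate the same closed $\OO$-subalgebra $\mathcal E\subset E$ as $G_p$.
\end{lemma}
\begin{proof}
Each $\mu_i/\mu_j$ is unramified, so the image of $H^1(G_p,\mu_i/\mu_j)$ in $\operatorname{Hom}(I_p,k)$ is a line. There are at most three such lines. Their kernels on wild inertia are open of index at least $3$, so we can choose $\gamma$ outside all of them. The case $i=j$ gives the assertion about $\eps(\gamma)$.

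The simple $\mathcal E$-modules are the $\mu_i$, so $\phi$ generates $\mathcal E$ modulo its radical $\mathfrak r$. If $\phi$ and $\gamma$ did not generate $\mathcal E$, they would not generate $\mathcal E/(\mathfrak r^2,\varpi)$. Some nonsplit extension of $\mu_j$ by $\mu_i$ would then split on $\phi$ and $\gamma$. Such an extension is unramified by the choice of $\gamma$, hence split. This is a contradiction.
\end{proof}

In $E$ put $\eta=\gamma-1$, $\xi=\phi\gamma-\gamma\phi$ and $\delta=-\det\xi$. Write $x^*=\tr x-x$. The algebra $E$ embeds in a ring of $2\times2$ matrices, so the following matrix identities hold:
\begin{equation}\label{eq:id}
\xi^2=\delta,\quad \xi\phi=\phi^*\xi,\quad \xi\eta=\eta^*\xi,\quad \tr(\eta\xi)=0,\quad \tr(\eta\xi\phi)=\delta.
\end{equation}
Fix $r\ge1$, and put $w=1+(p-1)p^r$ and $\kappa=\eps(\gamma)^{w-1}$. We claim that
\begin{equation}\label{eq:reg}
\det\eta,\quad \det\gamma-\kappa,\quad \delta,\quad p
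\end{equation}
is a regular sequence on $R$ and $E$. At a $k'[[t]]$-valued common zero, $\phi$ and $\gamma$ have a common eigenvector over an extension field, and $\gamma$ is unipotent. By Lemma~\ref{lem:gamma}, the trace on $G_p$ is a sum of two unramified characters. By Proposition~\ref{prop:charp}, the point is constant. So Lemma~\ref{lem:cm} applies.

\subsection{Forms of weight one}
Let $\Gamma_N=\Gamma_0(N^2)\cap\Gamma_1(N)$. It is conjugate to $\Gamma(N)$ and has index at most $N^3$. Let $X$ be its compact modular curve over $\Z[1/N]$, with the cusp $\infty$ rational, and let $Y\subset X$ be the open modular curve.

A cuspidal or Eisenstein newform whose level divides a power of $N$ lies on $\Gamma_N$ if and only if its $p$-adic representation satisfies \eqref{eq:level}. Indeed, \eqref{eq:level} bounds the conductor exponent by $2v_\ell(N)$ and that of the determinant by $v_\ell(N)$. For the converse, two equal positive breaks $u$ give conductor exponent $2u+2$, and if the breaks differ then the larger is the break of the determinant.

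Let $\pr$ delete from a $q$-expansion the terms $q^n$ with $(n,N)>1$. It is a $\Z[1/N]$-linear combination of translations by multiples of $1/N$, and these normalize $\Gamma_N$. So $\pr$ is an idempotent on forms with coefficients in any $\Z[1/N]$-module.

Put
\[
M=E/(\xi E+\eta E+(\det\gamma-\kappa)E).
\]
By \eqref{eq:id}, $\phi$ acts on $M$ by left multiplication. Let $\T$ be the image of $R[\phi]$ in $\operatorname{End}(M)$.

\begin{proposition}\label{prop:ord}
The ring $\T$ is reduced, and finite flat over $\Z_p$. Each $\overline\Q_p$-point of $\T$ comes from an ordinary cuspidal or Eisenstein newform of weight $w$ on $\Gamma_N$, and it sends $\phi$ to the unit root at $p$.
\end{proposition}
\begin{proof}
As $\xi^2=\delta$ is regular on $E$, the module $E/\xi E$ is Cohen--Macaulay of dimension three. The elements $\phi$ and $\gamma$ commute on it. Its quotient by $\eta$, $\det\gamma-\kappa$ and $p$ is killed by \eqref{eq:reg}, so it has finite length. These three elements lie in the Jacobson radical of the acting ring, and hence they form a regular sequence. So $M$ and $\T$ are finite flat over $\Z_p$.

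Let $x$ be a point of the support of $M[1/p]$, with completed local ring $R_x$ and representation $\rho_x$. The eigenvalues $1,\kappa$ of $\rho_x(\gamma)$ are distinct. Use the resulting idempotents to write $E_x=\left(\begin{smallmatrix}R_x&B'\\ C'&R_x\end{smallmatrix}\right)$ and $\gamma=\operatorname{diag}(\gamma_1,\gamma_2)$, with $\gamma_1$ lifting $1$. Let $\beta\in B'$ be the upper right entry of $\phi$. Then
\[
M_x=(R_x/\beta C'\oplus B'/R_x\beta)\otimes_{R_x}R_x/(\gamma_1-1,\gamma_2-\kappa).
\]
This module is killed by $\mathfrak j=(\beta C',\gamma_1-1,\gamma_2-\kappa)$, and $\phi$ acts on it by its upper left entry. We show that $R_x/\mathfrak j$ is a field and that $\rho_x$ is modular. The level is then $\Gamma_N$ by the criterion above.

Suppose that $\rho_x$ is irreducible. By Lemma~\ref{lem:gamma}, its deformation over any Artinian quotient of $R_x/\mathfrak j$ is, on $G_p$, an extension of an unramified character by an unramified twist of $\eps^{w-1}$. As $w\ge3$, it is crystalline. By Theorem~\ref{thm:mod}(i), $\rho_x$ comes from an ordinary newform of weight $w$ and level prime to $p$. Such a form has no complex multiplication by a field ramified at $p$. Theorem~\ref{thm:mod}(ii) shows that the tangent space of $R_x/\mathfrak j$ is zero.

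Suppose that $\rho_x$ is reducible. Then $\rho_x=\chi_1\oplus\chi_2\eps^{w-1}$ with $\chi_1,\chi_2$ of finite order and unramified at $p$, so it comes from an Eisenstein series. A nonzero functional on $B'/(\mathfrak m_xB'+R_x\beta)$ would give a nonzero class in $H^1(G,\chi_1\chi_2^{-1}\eps^{1-w})$ that is trivial on $G_p$. The local $H^1$ vanishes at every $\ell\mid N$. By Poitou--Tate duality, $H^2(G,\chi_1^{-1}\chi_2\eps^w)$ would be nonzero, contrary to Soul\'e's theorem \cite{Soule}.

Hence $B'=R_x\beta$ and $B'C'\subset\mathfrak j$. Modulo $\mathfrak j$ the trace is thus a sum of two characters with prescribed values at $\gamma$. These have no deformations, because $H^1(G,\Q_p)$ is spanned by $\log\eps$.
\end{proof}

Define $f=\sum a_nq^n\in\bar R[[q]]$ by
\[
\sum a_nn^{-s}=\prod_{\ell\nmid N}\bigl(1-\tr(\mathrm{Frob}_\ell)\ell^{-s}+\det(\mathrm{Frob}_\ell)\ell^{-2s}\bigr)^{-1}.
\]
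The product includes $\ell=p$.

\begin{proposition}\label{prop:wt1}
The ring $\bar R$ is finite over $\Z_p$. For every additive map $\lambda:\bar R\to\Z/p^r$, the series $\lambda(f)$ lies in $H^0(X_{\Z/p^r},\omega)$.
\end{proposition}
\begin{proof}
Put $A=\bar R/p^r$ and $A'=A[Z]/(Z^2-\tr(\phi)Z+\det\phi)$. We first show that $\phi\mapsto Z$ defines a surjection $\T\to A'$. This also gives the finiteness of $\bar R$.

Let $R_1=R/(\det\eta,\det\gamma-\kappa)$, which maps onto $A$. Suppose that $b_0+b_1\phi$ kills $M$, with $b_0,b_1\in R_1$. Then
\[
b_0+b_1\phi=\eta x+\xi y\qquad\text{in }E\otimes_RR_1
\]
for some $x,y$. Multiply on the left by $\eta\xi$ and take traces. Since $\eta\xi\eta=\det(\eta)\xi=0$, \eqref{eq:id} gives $\delta b_1=\delta\tr(\eta y)$. As $\delta$ is regular on $R_1$, we get $b_1=\tr(\eta y)$, which is zero in $A$. Both $\eta$ and $\xi$ lie in $\mathfrak I$, so the trace of the displayed equation shows that $b_0$ is also zero in $A$. This proves the claim.

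Define $F\in\T[[q]]$ by the same Euler product as $f$, but with factor $(1-\phi p^{-s})^{-1}$ at $p$. By Proposition~\ref{prop:ord}, $F$ is a $\T$-linear combination of forms of weight $w$ on $\Gamma_N\cap\Gamma_0(p)$ with $q$-expansions in $\Z_p[[q]]$. Its character is $\det\cdot\,\eps^{1-w}$. Such forms give sections over the ordinary locus \cite{Katz}.

Let $H$ be the Hasse invariant. Dividing by the canonical lift of $H^{p^r}$, we see that the image of $F$ in $A'[[q]]$ is a section of $\omega$ on $X^{\mathrm{ord}}_{A'}$. This image is $f(q)-(a_p-Z)f(q^p)$, and $1,a_p-Z$ is an $A$-basis of $A'$. So $f$ is a section of $\omega$ on $X^{\mathrm{ord}}_A$, with $\langle p\rangle f=\det(\phi)f$.

It remains to exclude poles at the supersingular points; compare \cite{Cal}. The operator $T=U+\langle p\rangle V$ acts on $W=H^0(Y^{\mathrm{ord}}_{\Z/p^r},\omega)$, and $Tf=a_pf$. Thus the series $\lambda(f)$ form a finite $T$-stable subgroup of $W$. By the $q$-expansion principle, the classical Hecke operator $T_p$ preserves $H^0(Y_{\Z_p},\omega)$. As $Y$ is affine, $T$ preserves $W_0=H^0(Y_{\Z/p^r},\omega)$.

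The quotient $Q=W/W_0$ is flat over $\Z/p^r$, so $Q[p]\simeq Q/p$. It suffices to show that $Q/p$ has no nonzero finite $T$-stable subgroup. Let $g\in W/p$ have maximal pole order $n\ge1$ at the supersingular points, which are the simple zeros of $H$. Since $H^nUg=T_p(H^ng)$, the poles of $Ug$ have order at most $n$. Since $H\cdot Vg=g^p$, the form $Vg$ has a pole of order $pn+1$. So $T$ strictly increases the pole order, as required.
\end{proof}

\subsection{Counting}
Return to the minimal coefficient rings $W(k)$; Proposition~\ref{prop:wt1} descends to them. Let $\mathbf R_p$ and $\mathbf E_p$ be the products of the $\bar R$ and of the $\bar E$, taking one $\bar\rho$ from each $\Gal(\overline\F_p/\F_p)$-orbit.

\begin{lemma}\label{lem:R}
The $\Z_p$-module $\mathbf R_p$ is generated by at most $N^3$ elements, and its torsion has order at most $\#H^1(X,\omega)[p^\infty]$. The ring $\mathbf R_p[1/p]$ is reduced, and its points come from weight-one newforms on $\Gamma_N$.
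\end{lemma}
\begin{proof}
The traces generate the ring $\mathbf R_p/p^r$. By Chebotarev's theorem, every product of traces is congruent modulo $p^r$ to a coefficient $a_n$ with $n$ squarefree. So $\lambda\mapsto\lambda(f)$ embeds the Pontryagin dual $\mathbf R_p^\vee$ in
\[
\mathcal H=\pr H^0(X,\omega\otimes\Q_p/\Z_p).
\]
The first bound follows from $h^0(X_{\F_p},\omega)\le\deg\omega+1\le N^3$.

The divisible part of $\mathcal H$ has index at most $\#H^1(X,\omega)[p^\infty]$. Its corank is the number of weight-one newforms on $\Gamma_N$, cuspidal or Eisenstein. These newforms give distinct $\overline\Q_p$-points of $\mathbf R_p$. Comparing ranks, they give all the points, $\mathbf R_p[1/p]$ is reduced, and $\mathbf R_p^\vee$ contains the divisible part of $\mathcal H$. The torsion bound follows.
\end{proof}

\begin{lemma}\label{lem:tors}
We have $\log\#H^1(X,\omega)_\tors\ll N^3\log N$.
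\end{lemma}
\begin{proof}
By Serre duality we may replace $\omega$ by $\omega(-\mathrm{cusps})$. The level-one forms $E_4$ and $\Delta$ have no common zero on $X$, and $H^1(X,\omega^j(-\mathrm{cusps}))=0$ for $j\ge3$. Their Koszul complex gives
\[
H^1(X,\omega(-\mathrm{cusps}))=S_{17}/\mathcal L,\qquad \mathcal L=\Delta S_5+E_4S_{13},
\]
where $S_j$ is the module of cusp forms of weight $j$ over $\Z[1/N]$. By Sturm's bound, the first $s=2N^3$ coefficients embed $S_j$ in $\Z[1/N]^s$ for $j\le17$.

For $dN'\mid N^2$ and $i\le s$, consider $\sum_ga_i(g)g(q^d)$, where $g$ runs over the cuspidal newforms of weight $j$ and exact level $N'$ on $\Gamma_N$. These forms span $S_j\otimes\Q$. Their coefficients are integers, and the first $s$ have size $N^{O(1)}$. So $\mathcal L$ has a submodule $\mathcal L'$ of finite index with a basis of integer vectors of size $N^{O(1)}$. The torsion of $S_{17}/\mathcal L$ is no larger than that of $\Z[1/N]^s/\mathcal L'$. The latter is bounded by any nonzero maximal minor of the basis, hence by $N^{O(s)}$.
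\end{proof}

Let $\Cl$ be the ray class group of $K=\Q(\zeta_N)$ modulo $N$, and put $e_p=v_p(\#\Cl)$. Minkowski's bound gives $\log\#\Cl\ll N\log N$.

\begin{lemma}\label{lem:E}
The group $G_{L_0}$ maps into $1+(\mathbf E_p)_\tors$, and
\[
\log\#(\mathbf E_p)_\tors\le(4+2e_p)\log\#(\mathbf R_p)_\tors+2e_p^2N^3\log p.
\]
\end{lemma}
\begin{proof}
If $\bar\rho$ is irreducible, then $\bar E=M_2(\bar R)$, and Lemma~\ref{lem:R} suffices. Let $\bar\rho$ be reducible, and put $J=\bar B\bar C$ and $e=e_p$.

Modulo $J$ the diagonal entries are characters of level $N$, so they are trivial on $G_K$. The upper right entry $b:G\to\bar B/J\bar B$ is then a homomorphism on $G_K$, and it factors through $\Cl$. We have $b(cgc^{-1})=-b(g)$ and $cgc^{-1}g^{-1}\in G_K$. So $2b(g)$ lies in the $\bar R$-span of $b(G_K)$ for every $g\in G$. Hence $\bar B/J\bar B$ is a quotient of $\Cl\otimes\bar R/J$, and the same holds for $\bar C$.

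It follows that $\bar B$ and $\bar C$ vanish at the reducible points of the reduced ring $\bar R[1/p]$. At its other points $\bar E$ is a matrix algebra. By Lemma~\ref{lem:R}, $G_{L_0}$ is trivial in $\bar E[1/p]$.

It also follows that $\bar B$ is generated by $e$ elements, and that $p^e\in\operatorname{Fitt}(\bar B)+J$. For $x\in\bar B_\tors$, $y\in\bar B$ and $z\in\bar C$, we have $(yz)x=(xz)y\in\bar R_\tors\bar B$. Thus $p^e\bar B_\tors\subset\bar R_\tors\bar B$, a group of order at most $(\#\bar R_\tors)^e$. If $d=\dim_{\F_p}\bar R/p$, then $\bar B_\tors$ is generated by $ed$ elements over $\Z_p$. Therefore
\[
\#\bar B_\tors\le(\#\bar R_\tors)^e\,p^{e^2d}.
\]
The same bound holds for $\bar C$. The numbers $d$ have sum at most $N^3$ by Lemma~\ref{lem:R}, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eff}]
By the proof of Lemma~\ref{lem:univ} and by Lemma~\ref{lem:E},
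\[
\log\#\rho(G_\Q)\le\log[L_0:\Q]+\sum_{p\nmid N}\log\#(\mathbf E_p)_\tors.
\]
There are at most $N^4$ weight-one newforms on $\Gamma_1(N^2)$, and each has Galois image of order $N^{O(1)}$. For reducible and dihedral forms this follows from the bound for ray class numbers of $\Q$ and of quadratic fields. For the others, the projective image has order at most $60$ and the determinant has order at most $N^2$. So $\log[L_0:\Q]\ll N^4\log N$.

We have $e_p\ll N\log N$ and $\sum_pe_p\log p\ll N\log N$. By Lemmas~\ref{lem:R}, \ref{lem:tors} and~\ref{lem:E}, the sum over $p$ is
\[
\ll N\log N\cdot N^3\log N+N^3(N\log N)^2\ll N^5(\log N)^2.
\]
All the implied constants are absolute and effective.

For the lower bound, let $N$ be a power of $2$ and put $\Phi=\Gal(\Q(\zeta_N)/\Q)$. The minus class group $\Cl^-$ of $\Q(\zeta_N)$ has odd order $h^-$, and $\log h^-\sim\frac18N\log N$ \cite[Theorems~4.20 and~10.4]{Wash}. The corresponding unramified extension has Galois group $\Cl^-\rtimes\Phi$ over $\Q$. Let
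\[
A=(\Z/h^-)[\Phi]/(c+1)\oplus\Cl^-,
\]
with $\Cl^-$ an ideal of square zero. Then $(x,g)\mapsto\left(\begin{smallmatrix}g&x\\0&1\end{smallmatrix}\right)$ is odd of level $N$, and its image has at least $h^-$ elements.
\end{proof}

\end{document}
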